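\documentclass[12pt,reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\L}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\ho}{{\hat\omega}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Gr}{Gr}

\title{Exponential mixing and quenched limit theorems for hyperbolic on average cocycles}
\author{Claude}
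\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an i.i.d.\ composition of $C^{1+\alpha}$ surface diffeomorphisms which is expanding on average has finitely many physical measures, whose basins cover almost every point. After a finite extension of the base, each of them has quenched exponential decay of correlations. It satisfies the quenched central limit theorem for all H\"older observables, and the local one for aperiodic observables. Nothing is assumed about the Jacobians, and the noise may be finitely supported. This carries the exponential mixing theorem of DeWitt and Dolgopyat from area preserving maps to arbitrary dissipative ones. The same conclusions hold in every dimension for local diffeomorphisms that are hyperbolic on average. The proof is spectral, and uses a norm built from small flat disks.
\end{abstract}

\section{Introduction}
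A basic problem in random dynamics is to decide which statistical properties follow from hyperbolicity that holds only on average. For piecewise monotone interval maps, Buzzi~\cite{Buzzi} derived quenched exponential decay of correlations from the condition $\E\inf_x\log|T_\omega'(x)|>0$, together with covering and integrability assumptions. Dragi\v cevi\'c and Sedro~\cite{DS} proved quenched limit theorems for this class over any ergodic base, for observables rescaled by a tempered random variable. See also~\cite{H} for non-uniformly expanding maps over a mixing base, and~\cite{D2} for random maps close to one hyperbolic map. In these works the hyperbolicity is uniform in the phase space once $\omega$ is fixed.

For diffeomorphisms, the natural condition has the infimum outside the expectation. An i.i.d.\ cocycle $T_\omega^n=T_{\sigma^{n-1}\omega}\circ\dots\circ T_\omega$ is called \emph{expanding on average} if, for some $n_0$,
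\begin{equation}\label{eoa}
\inf_{|v|=1}\E\log|DT_\omega^{n_0}v|>0 .
\end{equation}
This condition is $C^1$-open and requires no hyperbolicity of the individual maps. It underlies the stable ergodicity theorem of Dolgopyat and Krikorian~\cite{DK}, and it is a natural setting for the measure rigidity theorem of Brown and Rodriguez Hertz~\cite{BRH}. DeWitt and Dolgopyat~\cite{DD1} showed by a coupling argument that it implies quenched exponential mixing for \emph{area preserving} $C^2$ surface diffeomorphisms. We treat the case where no measure is assumed to be preserved.

\subsection{The spectral method for random diffeomorphisms}
The Nagaev--Guivarc'h method expresses characteristic functions of Birkhoff sums through twisted transfer operators; its quenched form is developed in~\cite{D,D2,DS}. It needs a Banach space on which these operators are quasi-compact. Under~\eqref{eoa} there need be no invariant cone field, so the anisotropic spaces of~\cite{BKL,GL,DL} are not available.

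For smooth volume preserving systems that expand covectors on average, DeWitt and Dolgopyat~\cite{DD2} found that Sobolev spaces can be used; see~\cite{DDZ} for ergodicity. In an $L^2$ estimate, however, the Jacobian enters with a fixed power, and for dissipative maps unlikely words can dominate the average. The results on rates beyond the conservative case therefore come with further hypotheses. Those of~\cite{DD2} and of B\'enard and Zhang~\cite{BZ} concern systems near the conservative regime. Ben Ovadia~\cite{BO} proves quasi-compactness for dissipative systems under a different condition, called effective expansion on average. For those systems Ben Ovadia and Hafouta~\cite{BOH} prove quenched central and local limit theorems, assuming also decay of correlations for the volume. On the qualitative side, the SRB property of hyperbolic stationary measures on surfaces is the subject of~\cite{BRH}. Carrasco, Obata, Saghin and Yang~\cite{COSY} study SRB measures for a deterministic counterpart of~\eqref{eoa}.

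\subsection{Main contributions of the present paper}
We show that on surfaces \eqref{eoa} alone gives finiteness of physical measures, exponential mixing and quenched limit theorems. In higher dimension, and for non-invertible maps, we assume that planes of some dimension $u$ are expanded on average, and that the directions transverse to them are contracted on average. Only the signs of these averages matter. We assume no domination, irreducibility, or regularity of the noise, and the observables are not rescaled.

The main new tool is a norm that tests a function against two kinds of \emph{atoms}. These are flat $u$-dimensional disks of size $r$, and differences of two such disks at a distance $\epsilon\ge r^{1+\delta}$. Penalizing short curves and comparing nearby ones is an idea of Demers and Liverani~\cite{DL}. The restriction $\epsilon\ge r^{1+\delta}$ recalls the scaling of curvelets, which Zhang has used in the conservative case according to~\cite{DD2}. It makes every fixed iterate act on every atom as an affine map, up to a negligible error. The Lasota--Yorke inequality then reduces to an estimate on \emph{small} powers of the derivative cocycle, and small powers are controlled by logarithmic averages. No stable manifolds or Pesin theory are needed.

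To pass from averaged to quenched statements we follow several points under the same noise, as in~\cite{DKK,ALS,BOH}. In particular, our division of frequencies in the local limit theorem is that of~\cite{BOH}. Here the sample measures and the centering are random and may be singular. We deal with this by using the four-point motion and Cram\'er's decomposition theorem.

\subsection{Statement of main theorems}
Let $M$ be a closed connected Riemannian manifold of dimension $d$ with volume $m$, and let $\alpha\in(0,1]$. We write $\|\phi\|_\alpha=\|\phi\|_\infty+[\phi]_\alpha$ for the H\"older norm. Let $(\Omega,\PP)=(\Omega_0,\PP_0)^{\mathbb Z}$ be the product of copies of a standard probability space, with the shift $\sigma$. Let $T_\omega\colon M\to M$ be a measurable family of local diffeomorphisms depending only on $\omega_0$. We assume that their $C^{1+\alpha}$ norms and the norms $\|(DT_\omega)^{-1}\|$ are uniformly bounded.

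The maps act on the bundle $\Gr_u$ of tangent $u$-planes, $1\le u\le d$. A non-empty open set $\U\subset\Gr_u$ is \emph{trapping} if all the sets $T_\omega(\overline\U)$ lie in one compact set $\mathcal K\subset\U$. We denote by $U$ its projection to $M$. The main case is $\U=\Gr_u$ and $U=M$. For $\xi=(x,E)\in\Gr_u$ let
\[
p_n(\omega,\xi)=\min_{v\in E,\,|v|=1}|D_xT_\omega^nv|,
\]
and let $q_n(\omega,\xi)$ be the norm of the map $T_xM/E\to T_{T^n_\omega x}M/D_xT^n_\omega E$ induced by $D_xT^n_\omega$. If $u=d$ we put $q_n=2^{-n}$. Throughout the paper we assume one of the following.
\begin{enumerate}
\item[(S)] \emph{Expanding on average surface diffeomorphisms.} We have $d=2$ and $u=1$, the $T_\omega$ are diffeomorphisms, and the set $\U$ of all lines over $U$ is trapping. Condition~\eqref{eoa} holds for the vectors based in $\overline U$.
\item[(H)] \emph{Hyperbolic on average cocycles.} There are $u$, a trapping set $\U\subset\Gr_u$ and $n_0\ge1$ such that
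\[
\inf_{\xi\in\overline\U}\E\log p_{n_0}(\cdot,\xi)>0>\sup_{\xi\in\overline\U}\E\log q_{n_0}(\cdot,\xi).
\]
\end{enumerate}
Recall that a probability measure $\nu$ is \emph{stationary} if $\E(T_\omega)_*\nu=\nu$.

\begin{theorem}[Physical measures]\label{thm:phys}
There are finitely many ergodic stationary measures $\nu_1,\dots,\nu_l$ such that, for $\PP\times m$-a.e.\ $(\omega,x)\in\Omega\times U$, the measures $\frac1n\sum_{j<n}\delta_{T_\omega^jx}$ converge to one of them. Each $\nu_i$ is the limit on a set of positive measure.

Moreover, there are $J\ge1$ and $\vartheta<1$ with the following property. For each $g\in C^\alpha(M)$ with compact support in $U$ there are a measure $\nu_g$ and a constant $C_g$ such that
\begin{equation}\label{annealed}
\Big|\E\int g\cdot\phi\circ T_\omega^{Jn}\,dm-\int\phi\,d\nu_g\Big|\le C_g\vartheta^n\|\phi\|_\alpha
\qquad(\phi\in C^\alpha(M),\ n\ge0).
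\end{equation}
\end{theorem}

Now fix $\nu\in\{\nu_1,\dots,\nu_l\}$, and let $\mu_\omega=\lim_n(T^n_{\sigma^{-n}\omega})_*\nu$ be its sample measures. The only obstruction to their mixing is a random permutation of finitely many pieces.

\begin{theorem}[Exponential mixing]\label{thm:mix}
There are $R\ge1$, a measurable decomposition $\mu_\omega=\frac1R\sum_{i=1}^R\mu_{(\omega,i)}$ into mutually singular probability measures, and permutations $\pi_\omega$ of $\{1,\dots,R\}$, with the following properties. Let $\hat\Omega=\Omega\times\{1,\dots,R\}$ carry the product of $\PP$ and the uniform measure. Then $\hat\sigma(\omega,i)=(\sigma\omega,\pi_\omega i)$ is ergodic, and $(T_\omega)_*\mu_\ho=\mu_{\hat\sigma\ho}$ for a.e.\ $\ho=(\omega,i)$. There are $\vartheta<1$ and $Z\in L^2(\hat\Omega)$ such that for a.e.\ $\ho$, all $\phi,\psi\in C^\alpha(M)$ and all $n\ge0$,
\begin{equation}\label{mixing}
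\Big|\int\phi\cdot\psi\circ T_\omega^n\,d\mu_\ho-\int\phi\,d\mu_\ho\int\psi\,d\mu_{\hat\sigma^n\ho}\Big|\le Z(\ho)\vartheta^n\|\phi\|_\alpha\|\psi\|_\alpha .
\end{equation}
\end{theorem}

Let $\psi_\omega\colon M\to\R$ be a measurable family depending only on $\omega_0$, with $\sup_\omega\|\psi_\omega\|_\alpha<\infty$. Put
\[
\bar\psi_\ho=\psi_\omega-\int\psi_\omega\,d\mu_\ho,\qquad
S_n(\ho,\cdot)=\sum_{j=0}^{n-1}\bar\psi_{\hat\sigma^j\ho}\circ T_\omega^j .
\]
The map $\hat\tau(\ho,x)=(\hat\sigma\ho,T_\omega x)$ preserves the measure $\hat\mu$ with fibers $\mu_\ho$.

\begin{theorem}[Central Limit Theorem]\label{thm:CLT}
There is $\Sigma\ge0$ such that for a.e.\ $\ho$ we have $\frac1n\int S_n^2\,d\mu_\ho\to\Sigma^2$, and the law of $S_n(\ho,\cdot)/\sqrt n$ under $\mu_\ho$ converges to $\mathcal N(0,\Sigma^2)$. We have $\Sigma=0$ if and only if $\bar\psi=f\circ\hat\tau-f$ for some $f\in L^2(\hat\mu)$.
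\end{theorem}

We call $\psi$ \emph{aperiodic} if there are no $t\in\R\setminus\{0\}$ and measurable $w\colon\hat\Omega\times M\to\mathbb S^1$ such that $e^{it\psi}w/(w\circ\hat\tau)$ agrees $\hat\mu$-a.e.\ with a function of $\ho$ alone.

\begin{theorem}[Local Central Limit Theorem]\label{thm:LCLT}
If $\psi$ is aperiodic, then $\Sigma>0$, and for a.e.\ $\ho$ and every bounded interval $I$,
\[
\lim_{n\to\infty}\sup_{y\in\R}\Big|\Sigma\sqrt n\,\mu_\ho\big(y+S_n(\ho,\cdot)\in I\big)-\frac{|I|}{\sqrt{2\pi}}e^{-y^2/(2n\Sigma^2)}\Big|=0 .
\]
\end{theorem}

Since $\alpha$ may be decreased, every H\"older exponent is covered. Unlike~\cite{DS}, we need independent noise and smooth maps. For large deviations we obtain only an upper bound (Remark~\ref{rem:LD}). Zero Lyapunov exponents in higher dimension, which are allowed in~\cite{DD2}, are not covered by (H).

\section{Preliminaries}

\subsection{Stationary measures and sample measures}\label{sec:sample}
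We let $T_\omega$ act diagonally on $M^k$; this is the \emph{$k$-point motion}. The associated skew product on $\Omega\times M^k$ is denoted by $\tau$. We use the following standard facts~\cite{Arnold,Kifer}.

The sample measures $\mu_\omega$ of a stationary measure $\nu$ on $M^k$ exist a.s.\ and depend only on the past $(\omega_j)_{j<0}$. They satisfy $(T_\omega)_*\mu_\omega=\mu_{\sigma\omega}$ and $\E\mu_\omega=\nu$. Conversely, an equivariant family that depends only on the past is the family of sample measures of its mean, which is stationary. The measure $\mu$ with fibers $\mu_\omega$ is $\tau$-invariant. Under $\mu$, the point $x$ has law $\nu$ and is independent of $(\omega_j)_{j\ge0}$.

Every $\tau$-invariant function agrees $\mu$-a.e.\ with a function of $x$ alone. To see this for a bounded function, approximate it by functions of $x$ and $(\omega_j)_{j\ge-n}$, and compose with $\tau^n$. This reduces the claim to the one-sided skew product, where it is Kakutani's random ergodic theorem~\cite[Chapter~I]{Kifer}. In particular, the ergodic components of $\mu$ correspond to those of $\nu$.

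Finally, if $\nu$ is stationary on $M$, then
\begin{equation}\label{nuk}
\nu^{(k)}:=\E\,\mu_\omega^{\otimes k}=\lim_{n\to\infty}\E\,(T^n_\omega)_*\nu^{\otimes k}
\end{equation}
is stationary on $M^k$. The limit is in the weak topology.

\subsection{Cocycles hyperbolic on average}
Both (S) and (H) are stable under $C^1$-small perturbations within our class of maps. Here are some examples.

\begin{example}
Let $g$ be a $C^{1+\alpha}$ diffeomorphism of $\mathbb S^2$ such that $\log|Dg\,v|$ has positive mean over the unit tangent bundle. Let $T_\omega=g\circ O_\omega$, where the law of the rotation $O_\omega$ is weakly close to Haar measure. This law may have finite support. Then (S) holds with $n_0=1$. The dissipation is arbitrary: $g$ may contract as strongly as we wish inside one cap, provided it twists strongly enough inside another.
\end{example}

\begin{example}
Let finitely many matrices generating a Zariski dense subgroup of $SL_d(\mathbb Z)$ act on $\mathbb T^d$. Suppose that no Lyapunov exponent of their random product $A_n$ vanishes, and that $u$ of them are positive. If the unit $u$-vector $w$ represents $E$, then
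\[
p_n\ge\frac{|\Lambda^uA_nw|}{\|\Lambda^{u-1}A_n\|},\qquad q_n\le\frac{\|\Lambda^{u+1}A_n\|}{|\Lambda^uA_nw|}.
\]
By irreducibility, $\frac1n\E\log|\Lambda^uA_nw|$ tends to the sum of the positive exponents, uniformly in $w$~\cite{BQ}. So (H) holds with $\U=\Gr_u$.
\end{example}

\begin{example}
For local diffeomorphisms of the circle, (H) with $\U=\Gr_1$ reads $\inf_x\E\log|(T_\omega^{n_0})'(x)|>0$. It allows each $T_\omega$ to have attracting periodic orbits. Condition (H) also holds near the hyperbolic attractors of a single diffeomorphism with a common unstable dimension, with $\U$ given by an unstable cone field. Hence $l$ and $R$ can exceed one.
\end{example}

By equicontinuity, the inequalities in (S) or (H) persist on a compact neighborhood $\U^+$ of $\overline\U$ which every $T_\omega$ maps into $\U$. In case (S) we take $\U^+$ to consist of all lines over a compact neighborhood $U^+$ of $\overline U$.

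\begin{lemma}\label{lem:drift}
Let $\mathcal Y\subset\U^+$ be mapped into itself by every $T_\omega$. Let $g_n(\omega,\xi)>0$, $\xi\in\mathcal Y$, depend on $\omega_0,\dots,\omega_{n-1}$ and satisfy $|\log g_n|\le Cn$ and
$g_{n+j}(\omega,\xi)\le g_n(\omega,\xi)\,g_j(\sigma^n\omega,T^n_\omega\xi)$.
If $\sup_{\mathcal Y}\E\log g_{n_1}<0$ for some $n_1$, then $\sup_{\mathcal Y}\E g_n^t\to0$ exponentially, for every small enough $t>0$.
\end{lemma}
\begin{proof}
Since $e^y\le1+y+y^2$ for $|y|\le1$, we have $\sup_{\mathcal Y}\E g_{n_1}^t<1$ for small $t>0$. Iterate, using independence.
\end{proof}

The lemma applies to $1/p_n$ in both cases, and to $q_n$ in case (H). The next proposition contains all that we shall use of the inequalities in (S) and (H). Given $b>0$, we put
\begin{equation}\label{exponents}
\delta=\frac\alpha2,\qquad a=\frac{\delta b}2,\qquad c=\frac a{1+\delta}=b-\frac{a+b}{1+\delta}.
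\end{equation}

\begin{proposition}\label{prop:mom}
There are $s\in(0,1)$, $b\in(0,\alpha/2)$ and a finite set $F\subset M$ with the following properties. Put $V=\dist(\cdot,F)^{-s}$, with $V=1$ if $F=\emptyset$. For $\xi=(x,E)\in\U^+$ with $x\notin F$, let
\[
v_n=\frac{V(T_\omega^nx)}{V(x)},\qquad
Y_n=v_n\big(p_n^{-a}+p_n^{-a-b}q_n^b+q_n^b+q_n^c\big).
\]
After discarding a null subset of $\Omega_0$, each $v_n$ is bounded in $(\omega,\xi)$, and
\[
\sup_{n,\xi}\|v_n\|_{L^4(\PP)}<\infty,\qquad\lim_{n\to\infty}\sup_\xi\|Y_n\|_{L^4(\PP)}=0 .
\]
\end{proposition}

In case (H) we take $F=\emptyset$, and the proposition follows from Lemma~\ref{lem:drift} and H\"older's inequality. The set $F$ is needed only in case (S), for finite orbits that have no negative exponent.

\subsection{Expanding on average surface diffeomorphisms}
In this subsection we assume (S) and prove Proposition~\ref{prop:mom}. A finite set $F$ is called invariant if $T_\omega F=F$ a.s. Every atom of a stationary measure lies in a finite invariant set: the atoms of largest mass form such a set, and one can remove it and repeat.

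We start from a classical Lyapunov function for the two-point motion~\cite{BS,DKK}. For $x\ne y$ in $U^+$ put $\Delta_n=\dist(T_\omega^nx,T_\omega^ny)$. By~\eqref{eoa} and the argument of Lemma~\ref{lem:drift}, there are $\delta_0,\chi_0>0$ and $s,\vartheta\in(0,1)$ such that
\begin{equation}\label{two}
\E\log\Delta_{n_0}\ge\log\Delta_0+\chi_0,\qquad
\E\Delta_{n_0}^{-8s}\le\vartheta\Delta_0^{-8s}\qquad\text{if }\Delta_0\le\delta_0 .
\end{equation}
The maps are uniformly bi-Lipschitz. Iteration therefore gives $\E\Delta_n^{-8s}\le C\vartheta^{n/n_0}\Delta_0^{-8s}+C$ for all $x\ne y$. Summing over $y$ in a finite invariant set $F\subset U^+$, we get
\begin{equation}\label{margulis}
\E\dist(T^n_\omega x,F)^{-8s}\le C\,\#F\,\big(\vartheta^{n/n_0}\dist(x,F)^{-8s}+1\big).
\end{equation}
Let $\nu$ be stationary on $U^+$. Truncate these two inequalities, integrate them against $\nu\otimes\nu$ and $\nu$, and let $n\to\infty$. Using~\eqref{nuk} and removing the truncation, we obtain
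\begin{align}
\int\dist(x,y)^{-8s}\,d\nu^{(2)}&\le C&&\text{if $\nu$ has no atoms,}\label{energy}\\
\int\dist(x,F)^{-8s}\,d\nu&\le C\,\#F&&\text{if $\nu(F)=0$.}\label{repel}
\end{align}

For a stationary measure $\tilde\nu$ on $\U^+$ put $Q(\tilde\nu)=\int\E\log q_1\,d\tilde\nu$. On a surface $q_n$ is multiplicative, and $p_nq_n=|\det DT^n_\omega|$.

\begin{lemma}\label{lem:neg}
If the projection $\nu$ of $\tilde\nu$ to $M$ has no atoms, then $Q(\tilde\nu)<0$.
\end{lemma}
\begin{proof}
The a.e.\ limits of $\frac1n\log p_n$ and $\frac1n\log q_n$ are the two Lyapunov exponents. The first is positive by Lemma~\ref{lem:drift}. So it suffices to show that the smaller exponent is negative $\mu$-a.e.

Suppose not. After restricting $\nu$ to an invariant set, we may assume that the smaller exponent is non-negative a.e. Write $T_\omega^{-n}=(T^n_{\sigma^{-n}\omega})^{-1}$. Then $\frac1n\int\log^+\|D_xT_\omega^{-n}\|\,d\mu\to0$. Given $\epsilon>0$, choose $n_1$ and $\delta_1>0$ so that
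\[
g(\omega,x)=\sup_{\dist(x,y)\le\delta_1}\log^+\|D_yT_\omega^{-n_1}\|
\]
has integral less than $\epsilon n_1$. By the maximal ergodic inequality, the set $A$ on which $\sum_{j<n}g\circ\tau^{-jn_1}\le2\epsilon nn_1$ for all $n$ has $\mu(A)\ge1/2$.

Put $r_n=\delta_2e^{-2\epsilon nn_1}$, with $\delta_2>0$ small. If $(\omega,x)\in A$ and $\dist(x,y)\le r_n$, then by induction
\begin{equation}\label{bowen}
\dist(T_\omega^{-j}x,T_\omega^{-j}y)\le\delta_0\qquad\text{for }0\le j\le nn_1 .
\end{equation}
We estimate the probability of~\eqref{bowen} for the measure with fibers $\mu_\omega\otimes\mu_\omega$. Partition $M$ into $O(r_n^{-2})$ sets $M_i$ of diameter at most $r_n$. By the Cauchy--Schwarz inequality, the probability is at least
\[
\E\sum_i\mu_\omega(A_\omega\cap M_i)^2\ge r_n^2/C .
\]
By invariance, it also equals the probability that $\Delta_j\le\delta_0$ for $0\le j\le nn_1$. By~\eqref{two} and~\eqref{energy}, this is at most $C\vartheta^{nn_1/n_0}$. The two bounds are incompatible if $4\epsilon n_0<|\log\vartheta|$.
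\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mom} in case (S)]
\emph{The set $F$.} Consider the minimal finite invariant subsets of $U^+$ over which there is a stationary $\tilde\nu$ with $Q(\tilde\nu)\ge0$. There are finitely many of them. Otherwise, measures over distinct such sets would accumulate on a stationary $\tilde\nu$ with $Q(\tilde\nu)\ge0$. By~\eqref{repel}, its projection would give no mass to any finite invariant set. So it would have no atoms, contrary to Lemma~\ref{lem:neg}.

Let $F$ be the union of these sets, and discard the null set of symbols for which $T_\omega F\neq F$. Then $|\log v_n|\le Cn$, and $\sup_{n,\xi}\E v_n^8<\infty$ by~\eqref{margulis}. By Lemma~\ref{lem:neg} and ergodic decomposition, $Q(\tilde\nu)<0$ whenever $\nu(F)=0$. Fix $L>\sup|\log q_1|$. Splitting $\tilde\nu$ into its parts over $F$ and off $F$, we get
\begin{equation}\label{Q}
Q(\tilde\nu)<L\,\nu(F)\qquad\text{for every stationary $\tilde\nu$ on $\U^+$.}
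\end{equation}

\emph{A corrected transverse rate.} Let $\tilde q_n=q_nv_n^{L_0}$, where $L_0=Ln_0/(s\chi_0)$. We claim that $\sup_\xi\E\log\tilde q_n<0$ for some $n$, the supremum being over the lines based in $U^+\setminus F$.

If not, choose such lines $\xi_n$, based at $x_n$, with $\E\log\tilde q_n(\cdot,\xi_n)\ge-1$. Along a subsequence, the average of the laws of $T^j_\omega\xi_n$, $0\le j<n$, converges to a stationary $\tilde\nu$. Then $\frac1n\E\log q_n(\cdot,\xi_n)\to Q(\tilde\nu)$. If $F=\emptyset$, this already contradicts~\eqref{Q}.

Otherwise, for small $\epsilon>0$ let $g=\log\min(\dist(\cdot,F),\epsilon)$ and $g_1=\E\,g\circ T_\omega^{n_0}-g$ on $U^+\setminus F$. With $C$ independent of $\epsilon$, we have $|g_1|\le C$, and $g_1=0$ where $\dist(\cdot,F)>C\epsilon$. By~\eqref{two}, $g_1\ge\chi_0$ where $\dist(\cdot,F)<\epsilon/C$. The function $g-\log\dist(\cdot,F)$ is bounded, so telescoping gives
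\[
\sum_{j<n}\E g_1(T_\omega^jx_n)=-\frac{n_0}s\,\E\log v_n(\cdot,\xi_n)+O_\epsilon(1).
\]
Divide by $n$. By weak convergence, the lower limit of the left side is at least
\[
\chi_0\nu(F)-C\nu\{0<\dist(\cdot,F)\le C\epsilon\}.
\]
Letting $\epsilon\to0$, we find $\limsup\frac1n\E\log\tilde q_n(\cdot,\xi_n)\le Q(\tilde\nu)-L\nu(F)<0$ along the subsequence. This contradiction proves the claim.

\emph{Conclusion.} Each term of $Y_n$ has the form $v_n^{1-L_0t'}p_n^{-t}\tilde q_n^{\,t'}$, where $t,t'\in[0,2b]$ are not both zero. If $2bL_0\le1$, its $L^4$ norm is at most
\[
\|1+v_n\|_{L^8}\,\|p_n^{-t}\|_{L^{16}}\,\|\tilde q_n^{\,t'}\|_{L^{16}} .
\]
For small $b$ this tends to zero uniformly in $\xi$, by Lemma~\ref{lem:drift}.
\end{proof}

\section{Twisted transfer operators}

\subsection{Adapted norms}
Fix $F$, $s$ and the exponents~\eqref{exponents} as in Proposition~\ref{prop:mom}. Note that $a+b<\alpha$. Our norm depends on two small parameters, $\beta\le1/4$ and $r_0\le\beta^{1/\delta}$, which will be chosen after an iterate $N$. Up to the choice of these parameters in Section~\ref{sec:qc}, constants denoted by $C,C_1,C_2,\dots$ are independent of $N$, $\beta$, $r_0$ and $\omega$. Constants denoted by $C_N$ may depend on $N$, but not on $\beta$, $r_0$ or $\omega$.

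Fix finitely many smooth embeddings $\kappa\colon\{y\in\R^d:|y|\le3\}\to M$, called charts, such that the sets $\kappa\{|y|<1\}$ cover $M$. Let $B$ be the closed unit ball of $\R^u$. For a $C^1$ immersion $\gamma$ from a subset of $\R^u$ to the domain of a chart $\kappa$, and a real function $\rho$, define the signed measure
\[
[\gamma,\rho]=(\kappa\circ\gamma)_*(\rho(z)\,dz).
\]
The pair $(\gamma,\rho)$ is \emph{admissible} if, wherever $\rho(z)\ne0$, we have $|\gamma(z)|<2$ and the tangent plane of $\kappa\circ\gamma$ at $z$ belongs to $\U$. Admissibility is preserved when $\rho$ is multiplied by a function.

The affine maps $\gamma\colon\R^u\to\R^d$ that occur below are injective, send $4B$ into the domain of the chart, and have $\|D\gamma\|$ below a small constant depending only on the atlas and on $F$. For such a map put
\[
\ell(\gamma)=\min\Big(r_0,\min_{|z|=1}|D\gamma\,z|\Big),\qquad
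W(\gamma)=\big(\dist(\kappa\gamma(0),F)+\|D\gamma\|\big)^{-s},
\]
with $W=1$ if $F=\emptyset$. We say that $\gamma$ has \emph{size} $r$ if all singular values of $D\gamma$ lie in $[r/2,2r]$.

\begin{definition}\label{def:atoms}
Let $0<r\le r_0$. Let $\rho\colon\R^u\to\R$ be non-zero, vanish outside $B$ and satisfy $\|\rho\|_\alpha\le1$. Let $\gamma,\tilde\gamma$ be affine maps of size $r$ into the same chart, with $(\gamma,\rho)$ and $(\tilde\gamma,\rho)$ admissible. A \emph{disk} is a measure
\[
\lambda=\frac{r^a}{W(\gamma)}\,[\gamma,\rho].
\]
If $\sup_B|\tilde\gamma-\gamma|\le\epsilon$ and $r^{1+\delta}\le\epsilon\le\beta r$, then the measure
\[
\lambda=\frac{r^a}{W(\gamma)}\Big(\frac{\beta r}\epsilon\Big)^b\big([\tilde\gamma,\rho]-[\gamma,\rho]\big)
\]
is a \emph{dipole}. Disks and dipoles are called \emph{atoms}. For $\phi\in C^\alpha(M)$ and a complex measure $\eta$ we put
\[
\|\phi\|=\sup_{\lambda\text{ an atom}}|\lambda(\phi)|,\qquad
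\|\eta\|_*=\sup\{|\eta(\phi)|:\phi\in C^\alpha(M),\ \|\phi\|\le1\}.
\]
\end{definition}

Every atom satisfies $\|\lambda\|_*\le1$, and $\|\cdot\|_*$ is lower semicontinuous under weak convergence. For a dipole we have $r^{a+b}\le\epsilon^{b-c}$. Since $W$ is bounded below, it follows that
\begin{equation}\label{embed}
\|\phi\|\le C\|\phi\|_c ,
\end{equation}
where the right side is the H\"older norm of exponent $c<\alpha$.

\begin{lemma}\label{lem:W}
Let $\gamma$ be affine.
\begin{enumerate}
\item If $|y-\gamma(0)|\le10\|D\gamma\|$, then $W(\gamma)\le CV(\kappa y)$. There is $z_0\in B$ such that $V(\kappa\gamma(z_0))\le CW(\gamma)$.
\item If $\tilde\gamma$ is affine and $\sup_B|\tilde\gamma-\gamma|\le\|D\gamma\|/2$, then $W(\tilde\gamma)\le CW(\gamma)$.
\item Let $B'$ be $B$ or $4B$. If $\Gamma$ agrees with $\gamma$ at a point of $B'$ and $\|D\Gamma-D\gamma\|\le\|D\gamma\|/2$ on $B'$, then $\int_{B'}V\circ\kappa\circ\Gamma\le CW(\gamma)$.
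\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $F\ne\emptyset$. The first two items follow from the triangle inequality; for $z_0$ one takes the center or an endpoint of the longest axis of $\gamma(B)$. The third is clear if $\dist(\kappa\gamma(0),F)$ exceeds a large multiple of $\|D\gamma\|$.

In the remaining case only one point of $F$ is near the image of $\kappa\circ\Gamma$. Hence $V\circ\kappa\circ\Gamma\le C|\Gamma-y_*|^{-s}$ for some $y_*\in\R^d$. Choose unit vectors $v,w$ with $\langle D\gamma\,v,w\rangle=\|D\gamma\|$. The derivative of $\langle\Gamma-y_*,w\rangle$ in the direction $v$ is at least $\|D\gamma\|/2$. Since $s<1$, Fubini's theorem bounds the integral by $C\|D\gamma\|^{-s}\le CW(\gamma)$.
\end{proof}

The next lemma cuts an ellipsoid into atoms. Its constant does not depend on the eccentricity of the ellipsoid.

\begin{lemma}\label{lem:cut}
Let $\gamma$ be affine, let $\rho$ vanish outside $2B$, and let $(\gamma,\rho)$ be admissible. For $0<\bar r\le\ell=\ell(\gamma)$,
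\begin{equation}\label{cut1}
\|[\gamma,\rho]\|_*\le CW(\gamma)\,\bar r^{-a}\big(\|\rho\|_\infty+(\bar r/\ell)^\alpha[\rho]_\alpha\big).
\end{equation}
Suppose also that $\tilde\gamma$ is affine, $(\tilde\gamma,\rho)$ is admissible, $\sup_{4B}|\tilde\gamma-\gamma|\le\epsilon$ and $\bar r^{1+\delta}\le\epsilon\le\bar r/2$. Then
\begin{equation}\label{cut2}
\|[\tilde\gamma,\rho]-[\gamma,\rho]\|_*\le CW(\gamma)\,\bar r^{-a}\Big(\frac\epsilon{\beta\bar r}\Big)^b\|\rho\|_\alpha .
\end{equation}
\end{lemma}
\begin{proof}
Fix a smooth $\chi\ge0$ supported in $B$ with $\sum_j\chi(\cdot-j)=1$, where $j$ runs over $u^{-1/2}\mathbb Z^u$. Write $D\gamma=OS$, with $O\colon\R^u\to\R^d$ isometric and $S$ positive definite. Put
\[
A_j(w)=\bar rS^{-1}(j+w),\qquad\gamma_j=\gamma\circ A_j,\qquad\rho_j=\chi\cdot\rho\circ A_j .
\]
Then $[\gamma,\rho]=\det(\bar rS^{-1})\sum_j[\gamma_j,\rho_j]$ and $D\gamma_j=\bar rO$. The norm $\|\rho_j\|_\alpha$ is at most $C$ times the last factor in~\eqref{cut1}.

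Keep only those $j$ for which $\rho_j\ne0$. The sets $A_jB$ lie in $4B$, have bounded overlap, and have volume proportional to $\det(\bar rS^{-1})$. So Lemma~\ref{lem:W} gives
\[
\det(\bar rS^{-1})\sum_jW(\gamma_j)\le C\int_{4B}V\circ\kappa\circ\gamma\le CW(\gamma).
\]
This proves~\eqref{cut1}.

For~\eqref{cut2}, the maps $\tilde\gamma_j=\tilde\gamma\circ A_j$ satisfy $\sup_B|\tilde\gamma_j-\gamma_j|\le\epsilon\le\bar r/2$. Thus they have size $\bar r$, and $W(\tilde\gamma_j)\le CW(\gamma_j)$. If $\epsilon\le\beta\bar r$, each $[\tilde\gamma_j,\rho_j]-[\gamma_j,\rho_j]$ is a multiple of a dipole. If $\epsilon>\beta\bar r$, we estimate its two terms as disks. Summing over $j$ gives~\eqref{cut2} in both cases.
\end{proof}

We record two special cases, under the same admissibility assumptions. If $\|\rho\|_\infty\le h^\alpha$ and $[\rho]_\alpha\le1$, where $0<h\le1$, then the choice $\bar r=h\ell(\gamma)$ gives
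\begin{equation}\label{small}
\|[\gamma,\rho]\|_*\le CW(\gamma)\,\ell(\gamma)^{-a}h^{\alpha-a}.
\end{equation}
If $\sup_{4B}|\tilde\gamma-\gamma|\le\epsilon\le\ell(\gamma)^{1+\delta}$, then the choice $\bar r=\epsilon^{1/(1+\delta)}$ gives
\begin{equation}\label{thin}
\|[\tilde\gamma,\rho]-[\gamma,\rho]\|_*\le CW(\gamma)\,\beta^{-b}\epsilon^c\|\rho\|_\alpha .
\end{equation}
The last bound allows us to replace a small curved disk by a flat one. We write $\Gamma_z$ for the affine map tangent to $\Gamma$ at $z$.

\begin{lemma}\label{lem:flat}
For each $L\ge1$ there is $C(L)$ such that the following holds if $r_0$ is small enough in terms of $L$. Let $r\le r_0$, and let $\Gamma$ map $B$ into a chart. Assume that the singular values of $D\Gamma$ lie in $[r/L,Lr]$ and that $[D\Gamma]_\alpha\le Lr^{1+\alpha}$. Let $\rho$ be as in Definition~\ref{def:atoms}, with $(\Gamma_z,\rho)$ admissible for all $z\in B$. Then for every $z_0\in B$,
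\[
\|[\Gamma,\rho]-[\Gamma_{z_0},\rho]\|_*\le C(L)\,W(\Gamma_{z_0})\,\beta^{-b}r^{(1+\alpha)c}.
\]
\end{lemma}
\begin{proof}
For $k\ge1$ consider the functions $\chi_{k,j}(z)=\chi(2^kz-j)$ whose support meets $B$, and choose a point $z_{k,j}$ in each intersection. For $k=0$ use the single function $1$ and the point $z_0$. The measures $\eta_k=\sum_j[\Gamma_{z_{k,j}},\chi_{k,j}\rho]$ converge weakly to $[\Gamma,\rho]$, and $\eta_0=[\Gamma_{z_0},\rho]$. We have
\[
\eta_k-\eta_{k-1}=\sum_{j,j'}\Big([\Gamma_{z_{k,j}},\chi_{k,j}\chi_{k-1,j'}\rho]-[\Gamma_{z_{k-1,j'}},\chi_{k,j}\chi_{k-1,j'}\rho]\Big),
\]
where for each $j$ only boundedly many $j'$ contribute.

In the term $(j,j')$ substitute $z=2^{-k}(j+w)$. This produces a factor $2^{-ku}$ and a density on $B$ with bounded H\"older norm. The first affine map, which we now call $\gamma_{k,j}$, has $\ell(\gamma_{k,j})\ge2^{-k}r/L$. The second differs from it on $4B$ by at most $\epsilon_k=CL(2^{-k}r)^{1+\alpha}$. Since $\delta<\alpha$, the bound~\eqref{thin} applies when $r_0$ is small.

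By Lemma~\ref{lem:W}, $W(\gamma_{k,j})\le CV(\kappa\Gamma(z))$ for all $z\in B$ with $|z-z_{k,j}|\le2^{-k}$. By its third item, $\sum_j2^{-ku}W(\gamma_{k,j})\le CW(\Gamma_{z_0})$. Therefore $\|\eta_k-\eta_{k-1}\|_*\le CW(\Gamma_{z_0})\beta^{-b}\epsilon_k^c$, and we sum over $k$.
\end{proof}

\begin{lemma}\label{lem:mult}
Let $\lambda$ be an atom of size $r$, let $x\in\kappa\gamma(B)$, and let $g\in C^\alpha(M)$. Then $\|(g-g(x))\lambda\|_*\le Cr^\alpha[g]_\alpha$. In particular, $\|g\phi\|\le C\|g\|_\alpha\|\phi\|$.
\end{lemma}
\begin{proof}
We may assume that $g$ is real, $g(x)=0$ and $[g]_\alpha=1$. The density $\rho_1=\rho\cdot g\circ\kappa\circ\gamma$ has $\|\rho_1\|_\alpha\le Cr^\alpha$, which settles the case of a disk. For a dipole,
\[
g\,([\tilde\gamma,\rho]-[\gamma,\rho])=([\tilde\gamma,\rho_1]-[\gamma,\rho_1])+[\tilde\gamma,\rho_2],
\]
where $\rho_2=\rho\cdot(g\circ\kappa\circ\tilde\gamma-g\circ\kappa\circ\gamma)$. We have $\|\rho_2\|_\infty\le C\epsilon^\alpha$ and $[\rho_2]_\alpha\le Cr^\alpha$. By~\eqref{small} with $h=\epsilon/r$, the last term has norm at most $Cr^\alpha W(\gamma)r^{-a}h^{\alpha-a}$. It remains to note that $h^{\alpha-a}\le(h/\beta)^b$.
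\end{proof}

Put $\iota(\lambda)=r/r_0$ for a disk of size $r$, and $\iota(\lambda)=0$ for a dipole.

\begin{lemma}\label{lem:compact}
For each $\zeta>0$, the set of atoms with $\iota(\lambda)\ge\zeta$ is totally bounded for $\|\cdot\|_*$.
\end{lemma}
\begin{proof}
Take a sequence of such disks. After passing to a subsequence, the chart is fixed, the maps $\gamma_i$ and the normalizing factors converge, and the densities $\rho_i$ converge uniformly. Let $\rho_{ij}$ be the pointwise median of $0$, $\rho_i$ and $\rho_j$. It vanishes wherever $\rho_i$ or $\rho_j$ does, lies between them, and has $\|\rho_{ij}\|_\alpha\le2$. Now
\[
[\gamma_i,\rho_i]-[\gamma_j,\rho_j]=[\gamma_i,\rho_i-\rho_{ij}]+\big([\gamma_i,\rho_{ij}]-[\gamma_j,\rho_{ij}]\big)+[\gamma_j,\rho_{ij}-\rho_j].
\]
All three terms tend to zero as $i,j\to\infty$, by~\eqref{small} and~\eqref{thin}.
\end{proof}

\subsection{A Lasota--Yorke inequality}
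The next proposition is the main estimate of the paper.

\begin{proposition}\label{prop:LY}
There is a constant $C_2$ with the following property. Let $N\ge1$, $L>0$ and $\epsilon_0\in(0,1)$. Take $\beta$ small enough, and then $r_0$ small enough. Then for each atom $\lambda$ there is a plane $\xi\in\U^+$, based outside $F$, such that
\begin{equation}\label{LY}
\|(T_\omega^N)_*(g\lambda)\|_*\le C_2Y_N(\omega,\xi)+C_2\,\iota(\lambda)^av_N(\omega,\xi)+\epsilon_0
\end{equation}
for all $\omega$ and all functions $g$ with $|g|\le1$ and $[g]_\alpha\le L$.
\end{proposition}
\begin{proof}
We first take $g=1$, and use the notation of Definition~\ref{def:atoms}. Choose $z_0$ as in Lemma~\ref{lem:W}, and let $\xi=(x,E)$ be the tangent plane of $\kappa\circ\gamma$ at $z_0$. It does not depend on $\omega$. It is $Cr_0$-close to $\U$, so it lies in $\U^+$. Write $T$, $p$, $q$, $v$ for $T_\omega^N$, $p_N$, $q_N$, $v_N$.

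Choose a chart $\kappa'$ with $Tx\in\kappa'\{|y|<1\}$. Let $G=\kappa'^{-1}\circ T\circ\kappa$, and let $G_0$ be the affine map tangent to $G$ at $\gamma(z_0)$. Put $\gamma_1=G_0\circ\gamma$. The charts distort norms by a bounded factor. Hence $DG_0$ expands the image of $D\gamma$ by at least $p/C$, and induces a map of norm at most $Cq$ on the quotient. By Lemma~\ref{lem:W},
\begin{equation}\label{Wimage}
W(\gamma_1)\le CV(Tx)=CvV(x)\le CvW(\gamma).
\end{equation}

Every affine map to which we apply the preceding lemmas below differs from $\gamma_1$ on $4B$ by at most $C_N(\beta+r_0^\alpha)r$. Also, $T\xi$ is $C_Nr_0^\alpha$-close to the compact set $\mathcal K\subset\U$. For small $\beta$ and $r_0$, each of these maps therefore has three properties:
\begin{itemize}
\item it is admissible with any density vanishing outside $2B$;
\item its weight $W$ is at most $CvW(\gamma)$, by~\eqref{Wimage};
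\item its smallest singular value is at least $pr/C_1$, for a constant $C_1\ge1$.
\end{itemize}

\emph{Step 1: linearization.} We have $T_*[\gamma,\rho]=[G\circ\gamma,\rho]$, and Lemma~\ref{lem:flat} gives
\[
\|T_*[\gamma,\rho]-[G_0\circ\gamma,\rho]\|_*\le C_NW(\gamma)\beta^{-b}r^{(1+\alpha)c}.
\]
For a dipole, the same bound holds with $\tilde\gamma$ in place of $\gamma$ on the left. Indeed, $(G\circ\tilde\gamma)_{z_0}$ and $G_0\circ\tilde\gamma$ differ by at most $C_Nr^{1+\alpha}$ on $4B$, so we can combine Lemma~\ref{lem:flat} with~\eqref{thin}.

For a disk, the normalized error is at most $C_N\beta^{-b}r_0^{(1+\alpha)c}$. For a dipole, $\epsilon\ge r^{1+\delta}$ and~\eqref{exponents} give
\[
r^a(\beta r/\epsilon)^b\le\beta^br^{a-\delta b}=\beta^br^{-(1+\delta)c}.
\]
So the normalized error is at most $C_Nr_0^{(\alpha-\delta)c}$. In both cases it is less than $\epsilon_0/3$ for small $r_0$, and we may replace $G$ by $G_0$.

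\emph{Step 2: disks.} Apply~\eqref{cut1} to $[\gamma_1,\rho]$ with $\bar r=\min(r_0,pr/C_1)$. After normalization the bound is
\[
Cv(r/\bar r)^a\le Cv\big(p^{-a}+(r/r_0)^a\big),
\]
as required.

\emph{Step 3: dipoles, tangential displacement.} Put $h=\epsilon/r\le\beta$. Decompose
\[
G_0\circ\tilde\gamma-\gamma_1=D\gamma_1\,f+f^\perp ,
\]
where $f\colon\R^u\to\R^u$ and $f^\perp\colon\R^u\to\R^d$ are affine and the values of $f^\perp$ are orthogonal to the image of $D\gamma_1$. After increasing $C_1$, we have on $4B$
\[
|f|\le C_Nh,\qquad|f^\perp|\le\epsilon_1:=C_1q\epsilon .
\]
Let $\gamma_2=\gamma_1\circ(\mathrm{id}+f)$, so that $G_0\circ\tilde\gamma=\gamma_2+f^\perp$. A change of variables gives
\[
[\gamma_2,\rho]-[\gamma_1,\rho]=[\gamma_1,\tilde\rho-\rho],\qquad
\tilde\rho=\frac{\rho\circ(\mathrm{id}+f)^{-1}}{\det(I+Df)}.
\]
The function $\tilde\rho-\rho$ vanishes outside $2B$, is bounded by $C_Nh^\alpha$, and has H\"older constant at most $C$. By~\eqref{small}, this term contributes after normalization at most
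\[
C_Nh^{\alpha-a}(\beta/h)^b\le C_N\beta^{\alpha-a},
\]
because $a+b<\alpha$. This is less than $\epsilon_0/3$ for small $\beta$.

\emph{Step 4: dipoles, normal displacement.} We apply~\eqref{cut2} to $[\gamma_2+f^\perp,\rho]-[\gamma_2,\rho]$, with $\epsilon_1$ in place of $\epsilon$ and
\[
\bar r=\min\big(pr/C_1,\ r_0,\ \epsilon_1^{1/(1+\delta)}\big).
\]
This is allowed: $\bar r^{1+\delta}\le\epsilon_1$ by definition, and $\epsilon_1\le C_N\beta r$ gives $\epsilon_1\le\bar r/2$ for small $\beta$. After normalization the bound is $Cv(r/\bar r)^{a+b}q^b$. Since $\epsilon\ge r^{1+\delta}$, we have $\epsilon_1^{1/(1+\delta)}\ge q^{1/(1+\delta)}r$. The three possible values of $\bar r$ thus give the bounds
\[
Cvp^{-a-b}q^b,\qquad Cvq^b,\qquad Cvq^{b-(a+b)/(1+\delta)}=Cvq^c .
\]
This proves~\eqref{LY} for $g=1$, with $2\epsilon_0/3$ in place of $\epsilon_0$.

\emph{Step 5: general $g$.} The case $g=1$ shows that $\|\phi\circ T\|\le C_N\|\phi\|$. Hence $\|T_*\eta\|_*\le C_N\|\eta\|_*$ for every measure $\eta$. By Lemma~\ref{lem:mult},
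\[
\|T_*(g\lambda)\|_*\le\|T_*\lambda\|_*+C_NLr_0^\alpha .
\]
The last term is less than $\epsilon_0/3$ for small $r_0$.
\end{proof}

\subsection{Quasi-compactness}\label{sec:qc}
Let $1\le k\le4$, and let $\T_k$ be the complex span of the functions $\phi_1\otimes\dots\otimes\phi_k$ on $M^k$, with $\phi_i\in C^\alpha(M)$. It is dense in $C(M^k)$. Put
\[
\|\Phi\|=\sup\{|(\lambda_1\otimes\dots\otimes\lambda_k)(\Phi)|:\lambda_1,\dots,\lambda_k\text{ atoms}\}.
\]
Let $\B_k$ be the Banach space obtained from this seminorm by passing to the quotient and completing. A measure on $M^k$ is \emph{regular} if its dual norm $\|\cdot\|_*$ is finite; we then regard it as an element of $\B_k^*$. Treating one variable at a time, we get
\begin{equation}\label{tensor}
\|\eta_1\otimes\dots\otimes\eta_k\|_*\le\|\eta_1\|_*\cdots\|\eta_k\|_* .
\end{equation}
By Lemma~\ref{lem:mult}, multiplication by $\phi_1\otimes\dots\otimes\phi_k$ has norm at most $C\prod\|\phi_i\|_\alpha$ on $\B_k$.

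Let $\Psi_\omega(x_1,\dots,x_k)=\sum_i\psi^i_\omega(x_i)$, where the $\psi_\omega^i$ are real, depend measurably on $\omega_0$, and satisfy $\|\psi^i_\omega\|_\alpha\le1$. For $\theta\in\mathbb C$ define
\[
P_\theta\Phi=\E\big[e^{\theta\Psi_\omega}\,\Phi\circ T_\omega\big],\qquad\L_\theta=P_\theta^*,\qquad\L=\L_0 .
\]
We always take $\beta$ and $r_0$ so small that Proposition~\ref{prop:LY} applies with $N=1$. By~\eqref{tensor}, the operators under the expectation are then bounded on $\B_k$, uniformly in $\omega$. The expectation is a Bochner integral: by~\eqref{embed}, uniform convergence on a bounded subset of $C^\alpha(M)$ implies convergence in $\B_1$. The map $\theta\mapsto P_\theta$ is entire. For a regular measure $\eta$ we have $\L_\theta\eta=\E\,(T_\omega)_*(e^{\theta\Psi_\omega}\eta)$.

\begin{theorem}\label{thm:qc}
For every $H>0$ one can choose $\beta$ and $r_0$ so that the following holds for all $k\le4$, all $\Psi$ as above and all $t\in[-H,H]$. The essential spectral radius of $\L_{it}$ on $\B_k^*$ is less than one, and for some $\vartheta<1$,
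\begin{equation}\label{dec}
\L_{it}^n=\sum_zz^n\,\Pi_z+O(\vartheta^n)
\end{equation}
in operator norm. The sum is over the finite, possibly empty, set of eigenvalues of modulus one, and the $\Pi_z$ are projections of finite rank.
\end{theorem}
\begin{proof}
By independence,
\[
\L_{it}^N(\lambda_1\otimes\dots\otimes\lambda_k)=\E\bigotimes_{j=1}^k(T_\omega^N)_*(g_{j,\omega}\lambda_j),
\]
where $|g_{j,\omega}|=1$ and $[g_{j,\omega}]_\alpha\le C_NH$. By Proposition~\ref{prop:mom}, the right side of~\eqref{LY} has $L^4$ norm at most a constant $C_3\ge1$ that does not depend on $N$. By the same proposition, we can choose $N$ large and $\zeta,\epsilon_0$ small so that this norm is at most $1/(4C_3^3)$ whenever $\iota(\lambda)<\zeta$. We then fix $\beta$ and $r_0$ by Proposition~\ref{prop:LY}. By~\eqref{tensor} and H\"older's inequality,
\[
\|\L_{it}^N(\lambda_1\otimes\dots\otimes\lambda_k)\|_*\le\tfrac14\qquad\text{if }\min_j\iota(\lambda_j)<\zeta .
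\]

The other products of atoms form a totally bounded set, by Lemma~\ref{lem:compact} and~\eqref{tensor}. So do their images under $\L_{it}^N$. Let $\{\eta_j\}$ be a finite $\frac14$-net for these images. Then
\[
\|P_{it}^N\Phi\|\le\tfrac14\|\Phi\|+\max_j|\eta_j(\Phi)|\qquad(\Phi\in\B_k).
\]
Hence the image of the unit ball under $P_{it}^N$ is covered by finitely many balls of radius $3/4$. By Nussbaum's formula~\cite{N}, the essential spectral radius of $P_{it}$ is at most $(3/4)^{1/N}$.

Let $\Pi$ be the spectral projection of $P_{it}$ for $\{|z|\ge1\}$. It has finite rank, so its range is $\Pi\T_k$. Every atom is a linear combination of disks, so products of disks separate the points of $\B_k$. If $\eta$ is such a product and $\Phi\in\T_k$, then $|\eta(P_{it}^n\Phi)|\le|\eta|(M^k)\|\Phi\|_\infty$ for all $n$. Also $P_{it}^n(1-\Pi)\Phi\to0$. Thus $P_{it}$ has bounded powers on the range of $\Pi$. Its eigenvalues there have modulus one and no Jordan blocks. Taking adjoints gives~\eqref{dec}.
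\end{proof}

From now on $H$, $\beta$ and $r_0$ are fixed, and constants may depend on them. Note that
\begin{equation}\label{cesaro}
\Pi_z=\lim_{n\to\infty}\frac1n\sum_{j<n}z^{-j}\L_{it}^j .
\end{equation}
In particular, $\Pi_z$ maps regular measures to regular measures.

\subsection{Peripheral spectrum and regularity of the leading eigenvalue}

\begin{lemma}\label{lem:finite}
Let $J\ge1$, and let $\nu$ be a regular probability measure on $M^k$ with $\L^J\nu=\nu$. Then $\nu$ has finitely many ergodic components for the $J$-step chain, and they are regular.
\end{lemma}
\begin{proof}
Let $\mathcal I$ be the invariant $\sigma$-algebra of this chain, and let $\Phi\in\T_k$. The measure $\Phi\nu$ is regular. By the mean ergodic theorem, the Ces\`aro limit of $\L^{Jn}(\Phi\nu)$ is $\E_\nu(\Phi|\mathcal I)\,\nu$. By~\eqref{dec}, these limits are regular and form a space of finite dimension. The functions $\E_\nu(\Phi|\mathcal I)$ are dense in $L^2(\mathcal I,\nu)$, so they exhaust it.
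\end{proof}

For a regular probability measure $\nu$, let $\D(\nu)$ be the closure in $\B_k^*$ of the regular measures $h\nu$ with $h$ bounded. If $\nu$ is stationary, then $\D(\nu)$ is invariant under every $\L_\theta$, and hence under the projections~\eqref{cesaro}.

\begin{lemma}\label{lem:periph}
Let $\nu$ be regular and stationary, let $|t|\le H$ and $|z|=1$. Every eigenvector of $\L_{it}$ in $\D(\nu)$ with eigenvalue $z$ is a measure $h\nu$, where $h$ is bounded and
\begin{equation}\label{eigen}
e^{it\Psi_\omega(x)}h(x)=z\,h(T_\omega x)\qquad\text{for $\PP\times\nu$-a.e.\ $(\omega,x)$.}
\end{equation}
If $t=0$ and such an eigenvector exists, then $z$ is a root of unity.
\end{lemma}
\begin{proof}
The operator $\L_{it}$ does not increase the supremum norm of densities with respect to $\nu$. So $\Pi_z$ preserves the set of regular measures with bounded density. Since $\Pi_z$ has finite rank, the image of this dense subspace is all of $\Pi_z\D(\nu)$. Thus the eigenvector is a measure $h\nu$ with $h$ bounded.

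The eigenvalue equation says that the right side of~\eqref{eigen} is the conditional expectation of the left side given $T_\omega x$. The two sides have the same $L^2$ norm, so they are equal.

Let $t=0$ and $j\ge1$. Choose $\Phi\in\T_k$ with $\int\Phi\,\bar h^j\,d\nu\ne0$. By~\eqref{eigen}, the integral of $\bar h^j$ against $z^{-jn}\L^n(\Phi\nu)$ does not depend on $n$. These measures have uniformly bounded densities, and $\T_k$ is dense in $L^1(\nu)$. So their Ces\`aro means do not tend to zero in $\B_k^*$. Hence every power $z^j$ belongs to the finite set of eigenvalues in~\eqref{dec}.
\end{proof}

\begin{proposition}\label{prop:Lambda}
Let $\nu$ be a regular ergodic stationary measure on $M^k$, and put $S_n\Psi=\sum_{j<n}\Psi_{\sigma^j\omega}\circ T_\omega^j$. There is a function $\Lambda$, analytic near $0$ and with $\Lambda(0)=0$, such that
\[
\E\int e^{\theta S_n\Psi}\,d\nu=e^{n\Lambda(\theta)}\big(1+O(|\theta|)\big),
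\]
uniformly in $n$ and in small $\theta\in\mathbb C$. The mean and the variance of $S_n\Psi$ under $\PP\times\nu$ are $n\Lambda'(0)+O(1)$ and $n\Lambda''(0)+O(1)$.
\end{proposition}
\begin{proof}
By~\eqref{dec} and Lemma~\ref{lem:periph}, there is $J$ such that $\L^{Jn}$ converges exponentially fast on $\D(\nu)$. Let $\nu'$ be an ergodic component of $\nu$ for the $J$-step chain. It is regular, and $\nu=\frac1J\sum_{j<J}\L^j\nu'$ because $\nu$ is ergodic.

The space $\D(\nu')\subset\D(\nu)$ is invariant under $\L_\theta^J$. On this space the limit of $\L^{Jn}$ is $\eta\mapsto\eta(1)\nu'$, by ergodicity of $\nu'$. So $\L^J$ has there a simple eigenvalue $1$ and a spectral gap. By analytic perturbation theory~\cite{Kato}, for small $\theta$ the operator $\L_\theta^J$ has on $\D(\nu')$ a leading eigenvalue $e^{J\Lambda(\theta)}$, and its $n$-th power has norm $O(|e^{Jn\Lambda(\theta)}|)$.

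Since $\L_\theta^{J-j}\L^j\nu'\in\D(\nu')$, the analytic functions $F_n(\theta)=e^{-n\Lambda(\theta)}(\L_\theta^n\nu)(1)$ are uniformly bounded near $0$. Also $F_n(0)=1$. All the assertions follow from Cauchy's estimates for $F_n$ and $\log F_n$.
\end{proof}

\section{Mixing and limit theorems}

\subsection{Proof of Theorem~\ref{thm:phys}}
Take $k=1$ and $t=0$. If $g\in C^\alpha(M)$ has compact support in $U$, then $gm$ is regular. Indeed, near each point of $U$ there is a family of parallel $u$-planes in a chart, all of which belong to $\U$. By a partition of unity and Fubini's theorem, $gm$ is an integral of bounded multiples of disks of a fixed size.

Let $\eta=gm$ be a probability measure, and put $\bar\nu=\Pi_1\eta$. This is a regular stationary measure, and $|\Pi_z\eta|\le\bar\nu$ by~\eqref{cesaro}. By Lemma~\ref{lem:periph}, $\Pi_z\eta=0$ unless $z$ is a root of unity. Let $J$ be a common multiple of the orders of the roots of unity in~\eqref{dec}. Then \eqref{annealed} follows from~\eqref{dec} and~\eqref{embed}. It extends to all $g$ by linearity.

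Now choose $g$ positive on the projection $K$ of $\mathcal K$ to $M$. By Lemma~\ref{lem:finite}, $\bar\nu=\sum_{i=1}^lw_i\nu_i$, where $w_i>0$ and the $\nu_i$ are distinct, ergodic and regular. We work on $(\Omega\times M,\PP\times\eta)$, with expectation $\E_\eta$. Put $x_j=T_\omega^jx$, and $A_n=\frac1n\sum_{j<n}\phi(x_j)$ for a real $\phi\in C^\alpha(M)$. For $i\le j$, \eqref{dec} gives
\[
\E_\eta[\phi(x_i)\phi(x_j)]=\big(\L^{j-i}(\phi\,\L^i\eta)\big)(\phi)=\sum_{z,z'}c_{z,z'}z^i(z')^{j-i}+O(\vartheta^i+\vartheta^{j-i}).
\]
Here $c_{1,1}=(\Pi_1(\phi\bar\nu))(\phi)=\sum_iw_i\nu_i(\phi)^2$. A term with $z'\ne1$ has bounded partial sums in $j$. A term with $z'=1\ne z$ has bounded partial sums in $i$. Therefore
\[
\E_\eta[A_nA_{n'}]=c_{1,1}+O(1/n),\qquad\E_\eta(A_n-A_{n'})^2=O(1/n)\qquad(n\le n'\le2n).
\]
It follows that $A_n$ converges a.s.\ along $n=\lceil(1+\epsilon)^j\rceil$, for each small $\epsilon>0$. Since $\phi$ is bounded, $A_n$ converges a.s.

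Using countably many $\phi$, we see that the empirical measures converge a.s.\ to a random measure $\varpi$. It is a.s.\ stationary, by the strong law for bounded martingale differences. Moreover,
\[
\E_\eta\varpi=\bar\nu,\qquad\E_\eta\,\varpi(\phi)^2=\sum_iw_i\nu_i(\phi)^2 .
\]
By the first identity and uniqueness of the ergodic decomposition, $\varpi=\sum_it_i\nu_i$ a.s., where $\E_\eta t_i=w_i$. The second identity then forces a.s.\ equality in $(\sum t_i\nu_i(\phi))^2\le\sum t_i\nu_i(\phi)^2$. Choose $\phi$ so that the numbers $\nu_i(\phi)$ are distinct. We conclude that $\varpi=\nu_i$ with probability $w_i$.

This proves the convergence for a.e.\ $(\omega,x)\in\Omega\times K$. It extends to $\Omega\times U$, since each $T_\omega$ is non-singular and maps $U$ into $K$. \qed

\medskip
Theorem~\ref{thm:phys} characterizes $\nu_1,\dots,\nu_l$ without reference to the norm. Hence these measures are regular for every choice of $H$.

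\subsection{Proof of Theorem~\ref{thm:mix}}
By~\eqref{nuk}, \eqref{tensor} and~\eqref{dec}, the measures $\nu^{(k)}$, $k\le4$, are regular. By Lemma~\ref{lem:finite}, they have finitely many ergodic components, all regular. We first deduce that the system is relatively weakly mixing over a finite extension of the base, in the sense of Furstenberg~\cite{F}.

\emph{Step 1: the finite extension.} Let $e$ be a Borel function on $M^2$, with finitely many values, that labels the ergodic components of $\nu^{(2)}$. Consider the measure with fibers $\mu_\omega^{\otimes2}$. By Section~\ref{sec:sample}, every invariant function for this measure is a.e.\ a function of $e$. Define a pseudometric on $M$ by
\[
d_\omega(x,x')=\mu_\omega\{y:e(x,y)\ne e(x',y)\}.
\]
Since $e$ is invariant and $(\mu_\omega)$ is equivariant, $d_\omega(x,x')$ is an invariant function. So it takes a.e.\ only finitely many values.

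The metric space associated with $(M,d_\omega)$ is separable, since it embeds in a finite product of copies of $L^1(\mu_\omega)$. On the support of the image of $\mu_\omega$ in this space, the distance takes finitely many values. So this support is discrete and countable. It follows that the mass $\mu_\omega\{x':d_\omega(x,x')=0\}$ is a.e.\ positive. This mass is an invariant function of $(\omega,x)$, so it is constant by ergodicity of $\nu$.

Hence $\mu_\omega$ is carried by a fixed number $R$ of classes of the relation $d_\omega=0$, each of mass $1/R$. Let $\mu_{(\omega,1)},\dots,\mu_{(\omega,R)}$ be the normalized restrictions of $\mu_\omega$ to these classes. We list them according to a fixed Borel linear order on probability measures, so that they depend measurably on the past of $\omega$. By invariance of $d_\omega$, the map $T_\omega$ sends almost all of each class into a single class, and distinct classes into distinct classes. This defines $\pi_\omega$ and gives $(T_\omega)_*\mu_\ho=\mu_{\hat\sigma\ho}$. The map $\hat\sigma$ is a factor of $(\tau,\mu)$, so it is ergodic.

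\emph{Step 2: ergodicity of the fibered powers.} Write $\hat\E$ for the expectation on $\hat\Omega$, and put $\hat\nu^{(k)}=\hat\E\,\mu_\ho^{\otimes k}$. This measure is stationary and is at most $R^{k-1}\nu^{(k)}$. So it is a combination of the ergodic components of $\nu^{(k)}$, and it is regular. We claim that it is ergodic for $k=2$ and $k=4$.

By the definition of the classes, $e(x,y)$ agrees $\mu_\ho^{\otimes2}$-a.e.\ with a function of $y$. The flip $(x,y)\mapsto(y,x)$ permutes the ergodic components of $\nu^{(2)}$, so $e(x,y)$ also agrees with a function of $x$. Thus $e$ is constant $\mu_\ho^{\otimes2}$-a.e., and the constant is a $\hat\sigma$-invariant function of $\ho$. Hence $\hat\nu^{(2)}$ is a single ergodic component of $\nu^{(2)}$. Since the classes are disjoint, the skew product over $\hat\Omega$ with fibers $\mu_\ho^{\otimes2}$ is ergodic as well.

Let $f,g$ be bounded real functions on $\hat\Omega\times M$ with zero means on the fibers. Applying this ergodicity to $f\otimes f$ and $g\otimes g$ gives
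\[
\frac1n\sum_{j<n}\hat\E\Big(\int f\cdot g\circ\hat\tau^j\,d\mu_\ho\Big)^2\to0 .
\]
So, in Ces\`aro mean, the correlations of two product functions on the fourth fibered power are asymptotic to those of their fiber means. As $\hat\sigma$ is ergodic, this power is ergodic. The same is then true of $\hat\nu^{(4)}$.

\emph{Step 3: decay in mean square.} For real $\phi,\psi\in C^\alpha(M)$, let $c_n(\phi,\psi)$ be the covariance in~\eqref{mixing}. Put $\tilde\phi=(\phi(x_1)-\phi(x_2))(\phi(x_3)-\phi(x_4))$, and define $\tilde\psi$ in the same way. By~\eqref{dec} and Lemma~\ref{lem:periph},
\[
4\,\hat\E\,c_n(\phi,\psi)^2=\big(\L^n(\tilde\phi\,\hat\nu^{(4)})\big)(\tilde\psi)=b_n+O\big(\vartheta^n\|\phi\|_\alpha^2\|\psi\|_\alpha^2\big),
\]
where the sequence $(b_n)$ is periodic. The left side is non-negative, so $b_n\ge0$. By Step~2, the mean of $(b_n)$ is $\hat\nu^{(4)}(\tilde\phi)\,\hat\nu^{(4)}(\tilde\psi)=0$. Hence $b_n=0$ for all $n$.

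\emph{Step 4: uniformity in the observables.} Let $c_n^*\le1$ be the supremum of $|c_n(\phi,\psi)|$ over real $\phi,\psi$ with $\|\phi\|_\alpha,\|\psi\|_\alpha\le1$. It is measurable, as the unit ball of $C^\alpha(M)$ is separable in the uniform norm.

For $\epsilon\in(0,1)$ take a partition of unity on $M$ by $O(\epsilon^{-d})$ functions $\chi_j$, with supports of diameter at most $\epsilon$ and Lipschitz constants $O(1/\epsilon)$. Approximating $\phi$ and $\psi$ by combinations of the $\chi_j$ gives
\[
c_n^*\le C\epsilon^\alpha+\sum_{i,j}|c_n(\chi_i,\chi_j)|,\qquad
\|c_n^*\|_{L^2(\hat\Omega)}\le C\epsilon^\alpha+C\epsilon^{-2d-2}\vartheta^{n/2}.
\]
Choosing $\epsilon$ exponentially small in $n$, we get $\|c_n^*\|_{L^2}\le C\vartheta_1^{2n}$ for some $\vartheta_1<1$. Then $\sum_n\vartheta_1^{-n}c_n^*$ belongs to $L^2(\hat\Omega)$, and~\eqref{mixing} follows. \qed

\subsection{Variance}
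We rescale $\psi$ so that $\|\psi_\omega\|_\alpha\le1$. By~\eqref{mixing},
\begin{equation}\label{cov}
\Big|\int\bar\psi\cdot\bar\psi\circ\hat\tau^j\,d\mu_\ho\Big|\le Z(\ho)\vartheta^j .
\end{equation}
Hence, for $n'\le n$,
\begin{equation}\label{incr}
\int(S_n-S_{n'})^2\,d\mu_\ho\le C\sum_{n'\le j<n}Z(\hat\sigma^j\ho).
\end{equation}
Define
\[
\Sigma^2=\int\bar\psi^2\,d\hat\mu+2\sum_{j\ge1}\int\bar\psi\cdot\bar\psi\circ\hat\tau^j\,d\hat\mu .
\]
Expand $S_n^2$, apply Birkhoff's theorem to each lag $j$, and bound the large lags by~\eqref{cov}. This gives $\frac1n\int S_n^2\,d\mu_\ho\to\Sigma^2$ a.s.

We also have $\int S_n^2\,d\hat\mu=n\Sigma^2+O(1)$. So $\Sigma=0$ exactly when $(S_n)$ is bounded in $L^2(\hat\mu)$. This holds if $\bar\psi$ is an $L^2$ coboundary. Conversely, if it holds and $-f$ is a weak limit point of $\frac1n\sum_{j\le n}S_j$, then $\bar\psi=f\circ\hat\tau-f$.

\subsection{Proof of Theorem~\ref{thm:CLT}}
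Let $\varphi_n(t)=\int e^{itS_n}\,d\mu_\ho$. We first determine its modulus, in which the random centering does not appear.

\begin{lemma}\label{lem:modulus}
For a.e.\ $\ho$,
\[
\lim_{n\to\infty}\int_{|t|\le\log n}\Big|\,|\varphi_n(t/\sqrt n)|-e^{-\Sigma^2t^2/2}\Big|\,dt=0 .
\]
\end{lemma}
\begin{proof}
For $k=2,4$ let $\Psi_\omega=\sum_{j=1}^k(-1)^{j-1}\psi_\omega(x_j)$. Then
\begin{equation}\label{replica}
\hat\E|\varphi_n(t)|^k=\E\int e^{itS_n\Psi}\,d\hat\nu^{(k)}=(\L_{it}^n\hat\nu^{(k)})(1).
\end{equation}
The sum $S_n\Psi$ has mean zero and variance $k\int S_n^2\,d\hat\mu$. So Proposition~\ref{prop:Lambda} gives, for small $t$,
\begin{equation}\label{expansion}
\hat\E|\varphi_n(t)|^k=\exp\Big(-\tfrac k2n\Sigma^2t^2+O(n|t|^3)\Big)\big(1+O(|t|)\big).
\end{equation}
Combining the cases $k=2$ and $k=4$, we obtain for $|t|\le2\log n$
\[
\hat\E\big(|\varphi_n(t/\sqrt n)|^2-e^{-\Sigma^2t^2}\big)^2=O(n^{-1/2}\log^3n).
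\]
Let $I_n$ be the integral in the statement, taken over the larger range $|t|\le2\log n$. For $x,y\ge0$ we have $|x-y|^4\le(x^2-y^2)^2$. So H\"older's inequality gives $\hat\E I_n^4=O(n^{-1/2}\log^7n)$. Hence $I_n\to0$ a.s.\ along $n_j=j^4$.

It remains to fill the gaps. The sum $Z_j=\sum_{n_j\le i<n_{j+1}}Z\circ\hat\sigma^i$ has $L^2$ norm $O(j^3)$. Thus $\sum_j(j^{-15/4}Z_j)^2<\infty$ a.s., and so $Z_j=O(j^{15/4})$ a.s. By~\eqref{incr} and the convergence of the variance, for $n_j\le n<n_{j+1}$,
\[
\big\|S_n/\sqrt n-S_{n_j}/\sqrt{n_j}\big\|_{L^2(\mu_\ho)}=O(j^{-1/8}).
\]
The two characteristic functions therefore differ by $O(|t|j^{-1/8})$. So the integral in the statement is at most $I_{n_j}+O(j^{-1/8}\log^2j)$.
\end{proof}

Fix $\ho$ for which Lemma~\ref{lem:modulus} holds and the variance converges. The variables $S_n/\sqrt n$ have mean zero and bounded variance. So their laws are tight, and every limit law has mean zero. Let $X,X'$ be independent variables with such a limit law. By Lemma~\ref{lem:modulus}, $X-X'$ has characteristic function $e^{-\Sigma^2t^2}$.

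Cram\'er's theorem states that if a sum of two independent variables is Gaussian, then each of them is Gaussian, possibly degenerate~\cite[XV.8]{Feller}. Hence $X$ has law $\mathcal N(0,\Sigma^2)$. \qed

\subsection{Proof of Theorem~\ref{thm:LCLT}}
If $\Sigma=0$, then $\bar\psi=f\circ\hat\tau-f$, and $w=e^{itf}$ contradicts aperiodicity. So $\Sigma>0$. Fix an integer $H$ and the corresponding norms. Take $k=2$ and $\Psi_\omega(x,y)=\psi_\omega(x)-\psi_\omega(y)$.

\begin{lemma}\label{lem:aper}
For $0<|t|\le H$, the spectral radius of $\L_{it}$ on $\D(\hat\nu^{(2)})$ is less than one.
\end{lemma}
\begin{proof}
Otherwise \eqref{dec} and Lemma~\ref{lem:periph} give a non-zero solution $h(x,y)$ of~\eqref{eigen}. Since $\hat\nu^{(2)}$ is ergodic, we may assume that $|h|=1$. The function
\[
h(x,y)\,\overline{h(x',y)}\,h(x',y')\,\overline{h(x,y')}
\]
is invariant for the four-point motion. So it is $\hat\nu^{(4)}$-a.e.\ equal to a constant of modulus one. Its integral is
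\[
\hat\E\iint\Big|\int h(x,y)\overline{h(x',y)}\,d\mu_\ho(y)\Big|^2d\mu_\ho(x)\,d\mu_\ho(x')\ge0,
\]
so the constant is $1$. By Fubini's theorem, for a.e.\ $\ho$ we have $h(x,y)=w_\ho(x)w'_\ho(y)$ a.e., with $|w_\ho|=|w_\ho'|=1$.

The function $w$ can be chosen jointly measurable. Indeed, take a dense sequence $(g_j)$ in $C(M)$. Let $w_\ho$ be the first non-zero function among the $\int h(\cdot,y)g_j(y)\,d\mu_\ho(y)$, divided by its modulus.

By~\eqref{eigen}, the function $e^{it\psi_\omega(x)}w_\ho(x)/w_{\hat\sigma\ho}(T_\omega x)$ agrees $\mu_\ho^{\otimes2}$-a.e.\ with a function of $y$. So it does not depend on $x$, which contradicts aperiodicity.
\end{proof}

By~\eqref{expansion}, there is $t_0>0$ such that $\hat\E|\varphi_n(t)|^2\le Ce^{-n\Sigma^2t^2/2}$ for $|t|\le t_0$. For $t_0\le|t|\le H$ we use~\eqref{replica}, Lemma~\ref{lem:aper}, the continuity of $t\mapsto\L_{it}$ and compactness. They give $\hat\E|\varphi_n(t)|^2\le C\vartheta^n$ for some $\vartheta<1$. Therefore
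\[
\sum_n\hat\E\int_{\log n\le|t|\le H\sqrt n}|\varphi_n(t/\sqrt n)|\,dt<\infty,
\]
and these integrals tend to zero a.s.

The functions $\varphi_n(t/\sqrt n)\mathbf 1_{|t|\le\log n}$ converge pointwise to $e^{-\Sigma^2t^2/2}$, by Theorem~\ref{thm:CLT}. Their $L^1$ norms converge to that of the limit, by Lemma~\ref{lem:modulus}. So they converge in $L^1$. We have shown that for a.e.\ $\ho$ and every integer $H$,
\begin{equation}\label{L1}
\lim_{n\to\infty}\int_{|t|\le H\sqrt n}\big|\varphi_n(t/\sqrt n)-e^{-\Sigma^2t^2/2}\big|\,dt=0 .
\end{equation}

Let $g\in L^1(\R)$ be continuous, with $\hat g(t)=\int e^{-ity}g(y)\,dy$ compactly supported. Fourier inversion and~\eqref{L1} give, uniformly in $y$,
\begin{align*}
\Sigma\sqrt n\int g(y+S_n)\,d\mu_\ho
&=\frac\Sigma{2\pi}\int\hat g(t/\sqrt n)\,e^{ity/\sqrt n}\varphi_n(t/\sqrt n)\,dt\\
&=\frac{\hat g(0)}{\sqrt{2\pi}}\,e^{-y^2/(2n\Sigma^2)}+o(1).
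\end{align*}
The indicator of a bounded interval lies between two such functions whose integrals are arbitrarily close, for instance the Beurling--Selberg functions~\cite{V}. This proves the theorem. \qed

\begin{remark}\label{rem:LD}
For small real $\theta$, Jensen's inequality and Proposition~\ref{prop:Lambda} give
\[
\int e^{\theta S_n}\,d\hat\mu\le\E\int e^{\theta S_n\Psi}\,d\hat\nu^{(2)}\le Ce^{Cn\theta^2}.
\]
This does not use aperiodicity. By Markov's inequality and the Borel--Cantelli lemma, there is $c_0>0$ such that for small $\epsilon>0$ and a.e.\ $\ho$,
\[
\limsup_{n\to\infty}\frac1n\log\mu_\ho(|S_n|>n\epsilon)\le-c_0\epsilon^2 .
\]
We do not prove that the limit exists, as it does in the setting of~\cite{DS}.
\end{remark}

\end{document}
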